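\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\dd}{\,d}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\Lip}{Lip}
\numberwithin{equation}{section}

\title[Mutual singularity without entropy]{Mutual singularity of invariant measures without entropy:\\ the Gauss map and irrational affine maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gauss map, invariant measure, singular measure, zero entropy, irrational rotation, M\"obius transformation}

\begin{document}
\begin{abstract}
Let $\mu$ be a non-atomic singular probability invariant under multiplication by an integer $b\ge2$ modulo one. We prove that $\mu$ is singular to every invariant probability of the Gauss map. It follows that $\delta_0$ is the only probability preserved by both maps, which settles the analogue of Furstenberg's $\times2,\times3$ problem for continued fractions and an integer base. We also prove that $h_*\mu$ is singular to every invariant probability of every integer base, whenever $h$ is an affine map with an irrational coefficient or a non-affine M\"obius map with algebraic coefficients. The measures may have zero entropy and need not be ergodic.
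\end{abstract}
\maketitle

\section{Introduction}

On $X\coloneqq[0,1)$, consider \textbf{multiplication} by $b>1$ and the \textbf{Gauss map},
\begin{equation}\label{eq:maps}
T_b(x)\coloneqq\{bx\},\qquad G(x)\coloneqq\{1/x\},\qquad G(0)\coloneqq0.
\end{equation}
Measures on $X$ are regarded as Borel measures on $\mathbb R$. A measure is \textbf{singular} if it is singular to Lebesgue measure $\lambda$. A real M\"obius map is \textbf{algebraic} if it has a matrix with algebraic entries, and \textbf{rational affine} if it has the form $x\mapsto sx+c$ with $s,c\in\mathbb Q$.

Each map in \eqref{eq:maps} has many non-atomic singular invariant probabilities. One expects that such a measure cannot be shared, even in part, by two unrelated expansions, and that a smooth change of variable cannot create a common part. Theorems of this kind usually assume positive entropy. Here we remove that assumption for an integer base paired with continued fractions, and for two families of changes of variable.

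\subsection{Main results}

We start with continued fractions.

\begin{theorem}\label{thm:gauss}
Let $b\ge2$ be an integer and let $\mu$ be a non-atomic singular $T_b$-invariant probability. Then $\mu\perp\nu$ for every $G$-invariant probability $\nu$.
\end{theorem}

The case $\nu=\mu$ leads to the classification of the common invariant probabilities.

\begin{corollary}\label{cor:common}
For every integer $b\ge2$, the only probability invariant under both $T_b$ and $G$ is $\delta_0$.
\end{corollary}

The second theorem allows a change of variable. Its two bases may be equal.

\begin{theorem}\label{thm:geometric}
Let $a,b\ge2$ be integers, let $\mu$ be a non-atomic singular $T_b$-invariant probability, and let $\nu$ be a $T_a$-invariant probability. Let $h$ be a real M\"obius map which is affine or algebraic. If $h$ is not rational affine, then
$$
h_*\mu\perp\nu .
$$
\end{theorem}

For example, $\mu$ is singular to each of its irrational translates, and to its images under $x\mapsto\{\sqrt2\,x\}$ and $x\mapsto\{1/x\}$. Rational affine maps must be excluded; see Section~\ref{sec:scope}. The theorem also applies to noninteger bases.

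\begin{corollary}\label{cor:beta}
Let $\mu$ be as in Theorem~\ref{thm:gauss}, and let $\beta>1$ satisfy $\beta^k\notin\mathbb Q$ for all $k\ge1$. Then $\mu$ is singular to every $T_\beta$-invariant probability.
\end{corollary}

\subsection{Previous work and proof strategy}

Furstenberg's problem, which grew out of \cite{Furstenberg}, asks whether $\lambda$ is the only non-atomic probability invariant under two multiplicatively independent integers. Rudolph \cite{Rudolph} and Johnson \cite{Johnson} proved this for jointly ergodic measures of positive entropy. Host \cite{Host} and Hochman and Shmerkin \cite{HS} obtained pointwise versions, again in positive entropy. For continued fractions, Einsiedler, Fishman and Shapira \cite{EFS} showed that typical points of a $T_b$-ergodic measure of positive dimension contain every finite pattern of partial quotients.

The closest earlier work is Hochman's geometric rigidity theorem \cite[Theorems 1.1 and 1.4]{H12}, which concerns ergodic measures of dimension strictly between zero and one. For one base, it confines to a discrete set the logarithmic derivative of a diffeomorphism that matches parts of two such measures. For independent bases, it excludes every $C^2$ diffeomorphism. These results contain the corresponding cases of Theorem~\ref{thm:geometric}. Hochman raises the question of removing the entropy assumption, and notes that doing so in full would solve Furstenberg's problem. Theorem~\ref{thm:geometric} removes it for the affine and algebraic M\"obius maps other than the rational affine ones. We do not treat general diffeomorphisms, and we prove nothing new about Furstenberg's original problem.

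Less is known in zero entropy. Hochman has obtained topological results, on smooth symmetries of invariant sets \cite{H18} and on dense orbits in an independent base \cite{H26}. The latter paper singles out $(T_b,G)$ as a noncommuting pair that its method does not reach. Tong \cite{Tong} determines the common invariant probabilities of an expanding circle map and a rotated locally bi-Lipschitz map, for rotation parameters outside a set of dimension zero. Zhao \cite{Zhao} classifies the common invariant probabilities of beta-transformations in two families, including an irrational base paired with an integer. These last two works assume that one measure is invariant under both maps. Our results allow two different measures with an arbitrarily small common part.

Our starting point is the idea of \cite{Zhao}. There, two compositions with the same pushforward differ by powers of an irrational rotation, and a telescoping sum produces a rotation-invariant measure, which singularity forces to vanish. We localize this argument. A common part of $\mu$ and $h_*\mu$ gives a Markov chain with stationary measure $\mu$, whose steps are built from $T_b$ and $h^{\pm1}$. Two compositions of $n$ steps that send a point to nearby places, with nearly equal derivatives, differ locally by a small translation. Telescoping along that translation shows that $\mu$ looks like Lebesgue measure at the corresponding scale. A singular invariant measure has few such scales, whereas exponentially many compositions produce many.

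Other ideas are also borrowed. Extracting translation invariance from a second symmetry goes back to \cite{Rudolph,Host,KS}. The use of exponential separation with an analysis over many scales follows \cite{H14}, and a sublinear information bound plays a similar role in \cite{Tong}. The chain is a form of the Metropolis construction. Lemma~\ref{lem:hellinger} is Kakutani's Hellinger martingale \cite{Kakutani}, and Lemma~\ref{lem:gelfond} is a special case of Gel'fond's criterion \cite{Gelfond}.

Section~\ref{sec:prelim} contains three lemmas on measures, and Section~\ref{sec:compare} contains the telescoping argument. Sections~\ref{sec:affine} and~\ref{sec:mobius} apply it to the two families. Section~\ref{sec:scope} discusses the excluded maps and two questions.

\section{Preliminaries}\label{sec:prelim}

From now on $\mu$ is a non-atomic singular probability invariant under $T\coloneqq T_b$. We may replace $b$ by any of its powers, and we assume $b\ge3$. Balls are open intervals of $\mathbb R$, and $\alpha(\varphi)\coloneqq\int\varphi\dd\alpha$. A M\"obius map $h$ \textbf{overlaps} a non-atomic measure $\sigma$ if $h_*\sigma\not\perp\sigma$. In that case $h^{-1}$ also overlaps $\sigma$.

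We use two \textbf{grids}. Their \textbf{cells} of level $m\ge0$ are the half-open intervals with consecutive endpoints in $b^{-m}\mathbb Z$ and in $(b+1)^{-1}+b^{-m}\mathbb Z$, respectively. Each grid is nested. Once a grid is fixed, $D_m(x)$ is its cell of level $m$ containing $x$. The two sets of endpoints are at distance $b^{-m}/(b+1)\ge2b^{-m-2}$. Hence
\begin{equation}\label{eq:grids}
B(x,b^{-m-2})\subset D_m(x)\ \text{ for at least one grid},\qquad
D_m(x)\subset B(x,b^{-m})\ \text{ for both}.
\end{equation}

Call $m$ a \textbf{$(K,l)$-flat scale} at $x$ if
$$
\mu\bigl(B(x,b^{-m-l})\bigr)\le Kb^{-l}\mu\bigl(B(x,b^{-m})\bigr).
$$
Singularity enters the telescoping argument through the following lemma.

\begin{lemma}\label{lem:flat}
Fix $K>0$. For $\mu$-almost every $x$, the upper density of the $(K,l)$-flat scales at $x$ tends to zero as $l\to\infty$.
\end{lemma}

\begin{proof}
Given $\gamma>0$, choose a finite union of intervals $U\subset X$ with $\lambda(U)<\gamma$ and $\mu(U)>1-\gamma$. Let $u(x)$ be the density of the times $m$ with $T^mx\notin U$. By Birkhoff's theorem, $\int u\dd\mu<\gamma$.

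Fix a grid and take $l$ large in terms of $U$ and $\gamma$. A cell $D$ of level $m$ has at most $2\gamma b^{l+2}$ subcells $Q$ of level $m+l+2$ that meet $\{v:\{b^mv\}\in U\}$. Let $E_m$ be the union, over all $D$, of those among them that satisfy $\mu(Q)\le Kb^{-l}\mu(D)$. Then
$$
\mu(E_m\cap D)\le2Kb^2\gamma\,\mu(D)
$$
for every $D$ of level $m$. Apply the strong law for bounded martingale differences on each residue class modulo $l+2$. It shows that $\{m:x\in E_m\}$ has upper density at most $2Kb^2\gamma$ almost everywhere.

Suppose that $m\ge2$ is $(K,l)$-flat at $x$. By \eqref{eq:grids}, one of the grids satisfies $\mu(D_{m+l}(x))\le Kb^{-l}\mu(D_{m-2}(x))$. Thus either $x\in E_{m-2}$ for that grid, or $T^{m-2}x\notin U$. The upper limit as $l\to\infty$ of the upper density in question is therefore at most $4Kb^2\gamma+u(x)$. Integrate and let $\gamma\to0$.
\end{proof}

Next we compare $\mu$, scale by scale, with a finite measure $\alpha\ll\mu$. Fix a grid and an integer $L\ge1$. With $D\coloneqq D_m(x)$, put
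$$
\Delta_m(\alpha,x)\coloneqq\sum_Q\left|\frac{\alpha(Q)}{\alpha(D)}-\frac{\mu(Q)}{\mu(D)}\right|,
$$
where $Q$ runs over the subcells of $D$ of level $m+L$. Set $\Delta_m\coloneqq2$ if $\alpha(D)=0$. If $\alpha(D)>0$ and $0\le\varphi\le1$ vanishes outside $D$, then
\begin{equation}\label{eq:test}
\left|\alpha(\varphi)-\frac{\alpha(D)}{\mu(D)}\mu(\varphi)\right|
\le\bigl(\Delta_m(\alpha,x)+2b^{-m-L}\Lip\varphi\bigr)\alpha(D).
\end{equation}

\begin{lemma}\label{lem:hellinger}
Let $(f_z)$ and $(q_z)$ be finite families of nonnegative Borel functions with $\sum_z\mu(f_z)\le1$ and $\sum_zq_z\le1$. Put $q_{z,m}(x)\coloneqq\inf_{D_m(x)}q_z$. For every $m\ge0$,
$$
\sum_z\int\sqrt{\frac{q_{z,m}}{f_z}}\,
\exp\Bigl(\frac18\sum_{i\ge0}\Delta_{m+iL}(f_z\mu,\cdot)^2\Bigr)\dd(f_z\mu)\le1 .
$$
\end{lemma}

\begin{proof}
Fix $z$, put $\alpha\coloneqq f_z\mu$, and let $g_j(x)\coloneqq\alpha(D_j(x))/\mu(D_j(x))$. On a cell $D$ of level $j$ with $\alpha(D)>0$, the $\alpha$-average of $\sqrt{g_j/g_{j+L}}$ is
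$$
A\coloneqq\sum_Q\sqrt{\frac{\alpha(Q)}{\alpha(D)}\,\frac{\mu(Q)}{\mu(D)}}.
$$
Cauchy--Schwarz gives $\Delta_j^2\le(2-2A)(2+2A)$, so $A\le\exp(-\Delta_j^2/8)$. Apply this successively at the levels $m+(N-1)L,\dots,m+L,m$. We obtain
$$
\int\sqrt{\frac{q_{z,m}}{g_{m+NL}}}\exp\Bigl(\frac18\sum_{i<N}\Delta_{m+iL}^2\Bigr)\dd\alpha
\le\int\sqrt{\frac{q_{z,m}}{g_m}}\dd\alpha
\le\sqrt{\mu(q_z)\,\mu(f_z)} .
$$
Since $g_j\to f_z$ almost everywhere, Fatou's lemma lets us take $N\to\infty$. Sum over $z$ and use Cauchy--Schwarz again.
\end{proof}

The last lemma turns a common part of two measures into an overlap.

\begin{lemma}\label{lem:recurrence}
Let $F$ be $G$, or $T_\beta$ for some real $\beta>1$, and let $\nu$ be an $F$-invariant probability. Let $\sigma\not\perp\nu$ be a finite non-atomic measure on $\mathbb R$. There is an irrational $y\in X$ such that, for infinitely many $k$, the M\"obius branch of $F^k$ at $y$ overlaps $\sigma$.
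\end{lemma}

\begin{proof}
Choose a Borel set $A$ of irrational points with $\nu(A)>0$ and $\nu|_A\ll\sigma$. Let $\psi$ be a branch of $F^k$ with domain $J$, and put $A'\coloneqq A\cap J\cap F^{-k}A$. Invariance gives $\psi_*(\nu|_{A'})\le\nu|_A$. Thus $\psi_*(\nu|_{A'})$ is absolutely continuous with respect to both $\sigma$ and $\psi_*\sigma$, and $\psi$ overlaps $\sigma$ if $\nu(A')>0$. There are countably many branches. Hence $\nu$-almost every $y\in A$ avoids all the null sets $A'$, and it returns to $A$ infinitely often by Poincar\'e recurrence.
\end{proof}

\section{Comparing compositions}\label{sec:compare}

Let $h$ be any real M\"obius map that overlaps $\mu$. Since $\mu$ has no atoms, there are a compact interval $I\subset(0,1)$ with $h(I)\subset(0,1)$ and a nonzero measure $\pi$ on $I$ such that
\begin{equation}\label{eq:pi}
\pi\le\mu,\qquad h_*\pi\le\mu .
\end{equation}
Replace $b$ by a power so large that $b|h'|>2$ on $I$ and $b|(h^{-1})'|>2$ on $h(I)$. Any larger power would do as well. Put
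$$
\rho_1\coloneqq\frac13\frac{d\pi}{d\mu},\qquad
\rho_{-1}\coloneqq\frac13\frac{d(h_*\pi)}{d\mu},\qquad
\rho_0\coloneqq1-\rho_1-\rho_{-1}.
$$
We choose $\rho_1$ and $\rho_{-1}$ with values in $[0,1/3]$, vanishing outside $I$ and $h(I)$ respectively.

Define a Markov chain as follows. The point $X_0$ has law $\mu$. Given $X_t$, choose $\eps_t\in\{-1,0,1\}$ with probabilities $\rho_{\eps}(X_t)$, and set
$$
d_t\coloneqq\lfloor b\,h^{\eps_t}(X_t)\rfloor,\qquad
\zeta_t\coloneqq(\eps_t,d_t),\qquad
X_{t+1}\coloneqq\phi_{\zeta_t}(X_t),
$$
where $\phi_{(\eps,d)}(u)\coloneqq b\,h^\eps(u)-d$. The map $h$ carries $\rho_1\mu$ to $\rho_{-1}\mu$, and $T$ preserves $\mu$. The chain is therefore stationary.

For a word $z=(\zeta_0,\dots,\zeta_{n-1})$, put $w_z\coloneqq\phi_{\zeta_{n-1}}\circ\dots\circ\phi_{\zeta_0}$. This is a M\"obius map of the projective line. Let $Z_n$ be the random word of length $n$, and define
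$$
p^+(\zeta\mid x)\coloneqq\PP(\zeta_0=\zeta\mid X_0=x),\qquad
p^-(\zeta\mid y)\coloneqq\PP(\zeta_0=\zeta\mid X_1=y),
$$
both extended by zero outside $X$. Then $\phi_\zeta$ carries $p^+(\zeta\mid\cdot)\mu$ to $p^-(\zeta\mid\cdot)\mu$. For a trajectory $x_{t+1}=\phi_{\zeta_t}(x_t)$, write
\begin{equation}\label{eq:products}
f_z^+(x_0)\coloneqq\prod_{t<n}p^+(\zeta_t\mid x_t),\qquad
f_z^-(x_n)\coloneqq\prod_{t<n}p^-(\zeta_t\mid x_{t+1}),\qquad
\alpha_z^\pm\coloneqq f_z^\pm\mu .
\end{equation}
The measures $\alpha_z^+$ and $\alpha_z^-$ are the unnormalized laws of $X_0$ and $X_n$ on the event $Z_n=z$, and
$$
(w_z)_*\alpha_z^+=\alpha_z^- .
$$
The word $z$ is \textbf{admissible} at $x$ if $f_z^+(x)>0$. It is then determined by $x$ and its signs $\eps_t$, and $w_z(x)\in X$.

Call $x$ \textbf{separated} if there is an integer $C\ge1$ such that, for infinitely many $n$,
\begin{equation}\label{eq:separated}
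|w_z(x)-w_{\tilde z}(x)|\ge b^{-Cn}
\quad\text{for all distinct words $z,\tilde z$ of length $n$ admissible at $x$}.
\end{equation}
This section proves the following statement.

\begin{proposition}\label{prop:main}
The separated points cannot have full $\mu$-measure.
\end{proposition}

We first record the distortion estimates. Let $z$ be admissible at $x$, and put
$$
w\coloneqq w_z,\qquad y\coloneqq w(x),\qquad k\coloneqq\lfloor\log_b|w'(x)|\rfloor .
$$
Near the points where $\zeta$ can be chosen, $|\phi_\zeta'|\ge2$ and the first two derivatives of $\phi_\zeta$ are bounded. Hence $0\le k=O(n)$, and there are $r_0,C_1>0$, independent of $z$ and $x$, with the following property. If $|v-y|\le r_0$ and $(v_t)$ is the trajectory along $z$ ending at $v_n=v$, then
\begin{equation}\label{eq:distortion}
|v_t-x_t|\le2^{t-n}|v-y|,\qquad
\left|\log\frac{(w^{-1})'(v)}{(w^{-1})'(y)}\right|\le C_1|v-y|\le\log2 .
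\end{equation}
The first bound follows by backward induction, and the second by summing it over $t$. In particular,
\begin{equation}\label{eq:balls}
B(x,rb^{-k-2})\subset w^{-1}B(y,r)\subset B(x,rb^{-k+1}),\qquad 0<r\le r_0 .
\end{equation}
Fix $j_0\ge0$ with $b^{2-j_0}\le r_0$.

The next lemma says that $\alpha_z^\pm$ are nearly proportional to $\mu$ at all but $o(n)$ small scales.

\begin{lemma}\label{lem:information}
Fix $L$ and a grid. Let $k$ be the integer associated with $z=Z_n$ and $x=X_0$. Almost surely,
$$
\sum_{m\ge k+j_0}\Delta_m(\alpha^+_{Z_n},X_0)^2+\sum_{j\ge j_0}\Delta_j(\alpha^-_{Z_n},X_n)^2=o(n).
$$
\end{lemma}

\begin{proof}
Let $\gamma>0$. There are strictly positive smooth functions $q^\pm(\zeta\mid\cdot)$ on the projective line, with $\sum_\zeta q^\pm(\zeta\mid\cdot)=1$, such that
$$
\EE\log^+\frac{p^+(\zeta_0\mid X_0)}{q^+(\zeta_0\mid X_0)}\le\gamma,\qquad
\EE\log^+\frac{p^-(\zeta_0\mid X_1)}{q^-(\zeta_0\mid X_1)}\le\gamma .
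$$
To obtain them, mix $p^\pm$ with a small multiple of the uniform probability vector, and approximate in $L^1(\mu)$ by smooth probability vectors with the same positive lower bound.

Define $q_z^\pm$ from $q^\pm$ by the products in \eqref{eq:products}. These are defined on the whole projective line, and $\sum_zq_z^\pm=1$ over the words of length $n$. Birkhoff's theorem shows that
$$
\Gamma\coloneqq\limsup_{n\to\infty}\frac1n\log^+\frac{f^+_{Z_n}(X_0)}{q^+_{Z_n}(X_0)}
\quad\text{satisfies}\quad\EE\Gamma\le\gamma .
$$
Apply Lemma~\ref{lem:hellinger}, Markov's inequality with threshold $n^4$, and the Borel--Cantelli lemma. Almost surely, for all large $n$ and all $0\le m\le n^2$,
$$
\frac18\sum_{i\ge0}\Delta_{m+iL}(\alpha^+_{Z_n},X_0)^2
\le\frac12\log\frac{f^+_{Z_n}(X_0)}{q^+_{Z_n,m}(X_0)}+4\log n .
$$
If $m\ge k+j_0$, then $D_m(X_0)\subset w^{-1}B(X_n,r_0)$ by \eqref{eq:balls}. The first bound in \eqref{eq:distortion} shows that $\log q^+_{Z_n}$ has oscillation $O(1)$ on this set, uniformly in $n$. So we may replace $q^+_{Z_n,m}$ by $q^+_{Z_n}$ at a cost of $O(1)$.

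Add the inequalities for $k+j_0\le m<k+j_0+L$. The first sum in the statement, divided by $n$, has upper limit at most $4L\Gamma$. That upper limit does not depend on $\gamma$, so it vanishes almost surely.

The second sum is treated in the same way, with $f^-$, $q^-$ and $X_n$. Here $\log q^-_{Z_n}$ has bounded oscillation on $B(X_n,r_0)$, which contains $D_j(X_n)$ for $j\ge j_0$.
\end{proof}

We now compare two compositions. For an integer $l\ge1$, put
$$
K\coloneqq5b^{13},\qquad L\coloneqq4l,\qquad\eta\coloneqq b^{-L},
$$
and choose $j_1\ge j_0+3$ with $C_1b^{-j_1}\le\eta$. Two words admissible at $x$ belong to the same \textbf{class} if they have the same $k$, the same sign of $w'(x)$, and the same value of $\lfloor\eta^{-1}\log|w'(x)|\rfloor$.

\begin{lemma}\label{lem:telescope}
Let $l$ be sufficiently large. Let $z,\tilde z$ be admissible at $x$ and in the same class, with endpoints $y,\tilde y$ satisfying $b^{-i}\le|y-\tilde y|<b^{1-i}$. Put
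$$
m\coloneqq i+k+2-l,\qquad j\coloneqq i+5-l .
$$
Suppose that $j\ge j_1$ and that, for both grids, the four numbers
$$
\Delta_m(\alpha_z^+,x),\qquad\Delta_m(\alpha_{\tilde z}^+,x),\qquad
\Delta_j(\alpha_z^-,y),\qquad\Delta_j(\alpha_{\tilde z}^-,\tilde y)
$$
are at most $\eta$. Then $m$ is a $(K,l)$-flat scale at $x$.
\end{lemma}

\begin{proof}
Write $w,\tilde w$ for the two maps, and put $r\coloneqq b^{-m}$ and $M\coloneqq\mu(B(x,r))$. Implied constants in this proof are absolute.

By \eqref{eq:grids}, choose cells $D\supset B(x,b^{-m-2})$ of level $m$ and $D'\supset B(y,b^{-j-2})$ of level $j$. Since $j=m+3-k$, \eqref{eq:balls} gives
$$
B(x,b^{-7}r)\subset w^{-1}D'\subset D\subset B(x,r).
$$
Let $\alpha$ be the multiple of $\alpha_z^+$ with $\alpha(D)=\mu(D)$. Then $(w_*\alpha)(D')\le M$. Put $c\coloneqq(w_*\alpha)(D')/\mu(D')$.

Suppose that $0\le\varphi\le1$ vanishes outside $B(x,b^{-7}r)$ and that $\Lip\varphi\le2b^l/r$. Then $\Lip(\varphi\circ w^{-1})\le4b^{l+j}$ by \eqref{eq:distortion}. Apply \eqref{eq:test} to $\alpha$ on $D$ and to $w_*\alpha$ on $D'$. Since $(w_*\alpha)(\varphi\circ w^{-1})=\alpha(\varphi)$, we get
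\begin{equation}\label{eq:transfer}
\mu(\varphi)=c\,\mu(\varphi\circ w^{-1})+O(b^l\eta M).
\end{equation}
The same formula holds for $\tilde w$, with a constant $\tilde c$. The hypotheses are symmetric, so we may assume $\tilde c\ge c$.

Put $\tau\coloneqq w^{-1}\circ\tilde w$ and $t\coloneqq\tau(x)-x$. The map $\tilde w$ sends $B(x,b^{-7}r)$ into $B(\tilde y,b^{-j-2})\subset B(y,b^{-j})$. By \eqref{eq:distortion} and the definition of a class, $\tau'=1+O(\eta)$ on $B(x,b^{-7}r)$. On that ball,
\begin{equation}\label{eq:translation}
\tau(u)=u+t+O(\eta r),\qquad b^{-l}r\le|t|\le b^{4-l}r .
\end{equation}

Now let $0\le\varphi\le1$ vanish outside $B(x,b^{-8}r)$, with $\Lip\varphi\le b^l/r$. Formula \eqref{eq:transfer} applies to $\varphi$ with $w$, and to $\varphi\circ\tau$ with $\tilde w$. The two right-hand integrals agree, because $\varphi\circ\tau\circ\tilde w^{-1}=\varphi\circ w^{-1}$. Using $\tilde c\ge c$ and then \eqref{eq:translation}, we obtain
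\begin{equation}\label{eq:step}
\mu(\varphi)\le\mu\bigl(\varphi(\cdot+t)\bigr)+O(b^l\eta M).
\end{equation}

Take $0\le\varphi_0\le1$ equal to one on $B(x,|t|)$ and to zero outside $B(x,2|t|)$, with Lipschitz constant $1/|t|$. Put $S\coloneqq b^{l-13}$ and $\varphi_s\coloneqq\varphi_0(\cdot+st)$ for $0\le s<S$. These functions vanish outside $B(x,b^{-8}r)$, and their sum is at most four. Telescoping \eqref{eq:step} gives $\mu(\varphi_0)\le\mu(\varphi_s)+O(b^{2l}\eta M)$. Averaging over $s$, we find
$$
\mu\bigl(B(x,b^{-l}r)\bigr)\le\mu(\varphi_0)\le\bigl(4b^{13-l}+O(b^{-2l})\bigr)M\le Kb^{-l}M .
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Suppose that almost every point is separated. By Birkhoff's theorem,
$$
-\frac1n\log f^+_{Z_n}(X_0)
$$
converges almost surely. The limit has positive expectation, because $0<\rho_1\le1/3$ on a set of positive measure.

Write $\PP_x$ for the law of the chain started at $x$. We can fix a separated point $x$ and a number $\kappa>0$ such that this limit exceeds $2\kappa$ with positive $\PP_x$-probability. We can also require that $x$ satisfies Lemma~\ref{lem:flat} for our $K$, and that Lemma~\ref{lem:information} holds $\PP_x$-almost surely for all $L$ and both grids.

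Let $C$ be as in \eqref{eq:separated}. Choose $\delta>0$ so small that, for large $n$,
\begin{equation}\label{eq:delta}
b^{\delta n}\sum_{s\le\delta n}\binom{Cn}{s}\le e^{\kappa n/2}.
\end{equation}
Choose $C'$ with $k+2\le C'n$ for all admissible words of length $n\ge1$. By Lemma~\ref{lem:flat}, we can fix a large $l$ such that, for large $n$, at most $\delta n/2$ of the scales $m\le(C+C')n$ are $(K,l)$-flat at $x$. This fixes $L$, $\eta$ and $j_1$.

Let $z$ be admissible at $x$ and of length $n$. For $1\le i\le Cn$, define $m$ and $j$ as in Lemma~\ref{lem:telescope}. Call $i$ \textbf{exceptional} for $z$ if $j<j_1$, or $m$ is $(K,l)$-flat at $x$, or one of $\Delta_m(\alpha_z^+,x)$ and $\Delta_j(\alpha_z^-,w_z(x))$ exceeds $\eta$ for some grid. Note that $j\ge j_1$ implies $m\ge k+j_0$. By Lemma~\ref{lem:information}, $Z_n$ has at most $\delta n$ exceptional indices for all large $n$, $\PP_x$-almost surely.

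Let $\mathcal Z_n$ consist of the admissible words with at most $\delta n$ exceptional indices and with $f_z^+(x)\le e^{-\kappa n}$. Then $\PP_x(Z_n\in\mathcal Z_n)\ge c_0$ for some $c_0>0$ and all large $n$. Since $\PP_x(Z_n=z)=f_z^+(x)$,
\begin{equation}\label{eq:many}
|\mathcal Z_n|\ge c_0e^{\kappa n}.
\end{equation}

Now take a large $n$ satisfying \eqref{eq:separated}. Consider the words of $\mathcal Z_n$ with a given class and a given set $\mathcal B$ of exceptional indices. Their endpoints are distinct, and the distance between two of them lies in $[b^{-i},b^{1-i})$ for some $1\le i\le Cn$. If $i\notin\mathcal B$, then Lemma~\ref{lem:telescope} makes $m$ flat, so that $i$ is exceptional after all. Thus $i\in\mathcal B$ for every pair.

A finite set of reals with this property has at most $b^{|\mathcal B|}$ elements. Indeed, if $i=\min\mathcal B$, the set is covered by $b$ half-open intervals of length $b^{-i}$, and in each of them only the indices in $\mathcal B\setminus\{i\}$ occur. The bound follows by induction.

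There are $O(n/\eta)$ classes. Hence \eqref{eq:delta} gives $|\mathcal Z_n|=O(n\eta^{-1}e^{\kappa n/2})$ for infinitely many $n$. This contradicts \eqref{eq:many}.
\end{proof}

\section{Irrational affine maps}\label{sec:affine}

For a translation, any two of our compositions differ by a power of one rotation.

\begin{proposition}\label{prop:translation}
No translation by an irrational number overlaps $\mu$.
\end{proposition}

\begin{proof}
Suppose that $h(u)=u+\theta$ overlaps $\mu$, with $\theta\notin\mathbb Q$, and form the chain of Section~\ref{sec:compare}. Then
$$
w_z(x)\equiv b^nx+\theta\sum_{t<n}\eps_tb^{n-t}\pmod1 .
$$
Since $b\ge3$, different sequences of signs give different sums. For distinct words admissible at $x$, it follows that $w_z(x)-w_{\tilde z}(x)\equiv R\theta$ for an integer $R$ with $0<|R|\le b^{n+2}$.

Let $q$ be a large denominator of a convergent of $\theta$, and choose $n$ with $b^{n+2}<q\le b^{n+3}$. The distance from $R\theta$ to $\mathbb Z$ is at least $1/(2q)$ whenever $0<|R|<q$, by the best approximation property. Thus \eqref{eq:separated} holds with $C=2$ for infinitely many $n$. Every point is separated, contrary to Proposition~\ref{prop:main}.
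\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometric} for affine $h$]
Suppose that $h_*\mu\not\perp\nu$. Apply Lemma~\ref{lem:recurrence} with $F=T_a$ and $\sigma=h_*\mu$. For infinitely many $k$, it gives maps
\begin{equation}\label{eq:conjugates}
g_k\coloneqq h^{-1}\circ\psi_k\circ h,\qquad\psi_k(u)\coloneqq a^ku-\lfloor a^ky\rfloor,
\end{equation}
that overlap $\mu$. The finite fixed point $y_k\coloneqq\lfloor a^ky\rfloor/(a^k-1)$ of $\psi_k$ is rational and tends to the irrational number $y$. So $y_k$ takes infinitely many values.

Since $h$ is not rational affine, $h^{-1}$ sends at most one rational number to a rational number. Choose $k$ with $\xi\coloneqq h^{-1}(y_k)$ irrational. Then
$$
g_k(u)=a^ku+\theta,\qquad\theta\coloneqq(1-a^k)\xi\notin\mathbb Q .
$$

Assume first that $a=b$. Take a nonzero $\pi\le\mu$ with $(g_k)_*\pi\le\mu$. After restriction, $\pi$ is carried by an interval on which $T^k(u)=b^ku-d$ for an integer $d$. The two measures $(T^k)_*\pi$ and $(g_k)_*\pi$ are dominated by $\mu$, and they differ by the translation through $\theta+d$. This contradicts Proposition~\ref{prop:translation}.

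For general $a$, the map $g_k$ is affine, is not rational affine, and overlaps $\mu$. This contradicts the case just proved, applied with $\nu=\mu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:beta}]
Otherwise Lemma~\ref{lem:recurrence} gives a branch of some $T_\beta^k$ that overlaps $\mu$. It is affine with irrational slope $\beta^k$, contrary to the affine case of Theorem~\ref{thm:geometric} with $\nu=\mu$.
\end{proof}

\section{M\"obius maps and the Gauss map}\label{sec:mobius}

The remaining statements rest on the following proposition.

\begin{proposition}\label{prop:mobius}
No non-affine algebraic M\"obius map overlaps $\mu$.
\end{proposition}

We must show that distinct admissible words give distinct maps, and that distinct maps have separated values. For the first purpose we use a non-archimedean place. Let $\mathbb K\subset\mathbb R$ be a number field containing the coefficients of the map. Fix an absolute value $|\cdot|_*$ on $\mathbb K$ above a prime divisor of $b$. Thus $|b|_*<1$, and $|d|_*\le1$ for $d\in\mathbb Z$.

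\begin{lemma}\label{lem:pole}
Let $h$ be a non-affine M\"obius map over $\mathbb K$ that overlaps $\mu$, and let $R>0$. There is a branch $\psi$ of a power of $T$ such that $h\circ\psi$ overlaps $\mu$ and $|(h\circ\psi)^{-1}(\infty)|_*>R$.
\end{lemma}

\begin{proof}
Put $v\coloneqq h^{-1}(\infty)$. Take $\pi$ as in \eqref{eq:pi}, and let $A\coloneqq\{d\pi/d\mu>0\}$. Call a pair $(k,d)$, with $k\ge1$, \textbf{allowed} if
$$
\mu\{x:T^kx\in A,\ \lfloor b^kx\rfloor=d\}>0 .
$$
For an allowed pair, $\psi(u)\coloneqq b^ku-d$ carries the restriction of $\mu$ to this set to a nonzero measure absolutely continuous with respect to $\pi$. Hence $h\circ\psi$ overlaps $\mu$. Its pole is $(v+d)/b^k$. If the lemma fails, then
$$
|v+d|_*\le R|b|_*^k\quad\text{for every allowed pair }(k,d).
$$

Suppose that $A'\coloneqq\{x\in A:T^sx\in A,\ \lfloor b^sx\rfloor=e\}$ has positive measure. For each $k$, the set $T^{-k}A'$ has positive measure too. So there is a $d$ for which both $(k,d)$ and $(k+s,b^sd+e)$ are allowed. Consequently,
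$$
|e-(b^s-1)v|_*=|(v+b^sd+e)-b^s(v+d)|_*\le R|b|_*^{k+s}.
$$
Letting $k\to\infty$ gives $e=(b^s-1)v$.

By Poincar\'e recurrence, almost every $x\in A$ therefore satisfies $\lfloor b^sx\rfloor=(b^s-1)v$ for infinitely many $s$. This forces $x=v$, which is impossible because $\mu$ has no atoms.
\end{proof}

For the second purpose we need a lower bound for polynomial values. The \textbf{height} of a polynomial is the largest modulus of a coefficient.

\begin{lemma}\label{lem:gelfond}
Let $x\in X$ be transcendental, and let $e\ge1$ be an integer, $H>1$ and $C>2e^2$. For infinitely many $n$, every nonzero integer polynomial $P$ of degree at most $e$ and height at most $H^n$ satisfies $|P(x)|\ge H^{-Cn}$.
\end{lemma}

\begin{proof}
Otherwise there is a counterexample for every large $n$. It has a nonconstant primitive irreducible factor $P_n$ with $|P_n(x)|<H^{-Cn/e}$. The height of $P_n$ is $O(H^n)$, by multiplicativity of the Mahler measure.

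The resultant of $P_n$ and $P_{n+1}$ is an integer. It equals $UP_n+VP_{n+1}$ for polynomials $U,V$ of degree less than $e$ and height $O(H^{2en})$. Evaluation at $x$ bounds it by $O(H^{2en-Cn/e})$, so it vanishes for large $n$. Then $P_{n+1}=\pm P_n$ for all large $n$, and this fixed polynomial vanishes at $x$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mobius}]
Suppose that such a map $h$ overlaps $\mu$. Precomposition with an affine map does not change the value at infinity. Apply Lemma~\ref{lem:pole} to $h^{-1}$, take the inverse of the result, and apply the lemma again. We may thus assume that
$$
1<|h(\infty)|_*<|h^{-1}(\infty)|_* .
$$
Put $V\coloneqq\{u\in\mathbb K:|u|_*>1\}\cup\{\infty\}$. The three points $h^{-\eps}(\infty)$, for $\eps\in\{-1,0,1\}$, are distinct and lie in $V$. Choose disjoint neighbourhoods $V_\eps\subset V$ of them in the topology defined by $|\cdot|_*$.

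For $u\in V$ and $d\in\mathbb Z$, we have $|(u+d)/b|_*>|b|_*^{-1}$. Form the chain of Section~\ref{sec:compare}, with $b$ replaced by a sufficiently high power. Continuity of $h^{-\eps}$ at infinity then gives
$$
\phi_{(\eps,d)}^{-1}(V)\subset V_\eps\quad\text{for all }\eps\text{ and }d.
$$
Hence $w_z^{-1}(\infty)\in V_{\eps_0}$, so the map $w_z$ determines $\eps_0$. If $z$ is admissible at $x$, then $x$ and $\eps_0$ determine $d_0$. Cancel $\phi_{\zeta_0}$ and repeat. This shows that distinct words of length $n$ admissible at $x$ give distinct maps.

Represent each $\phi_\zeta$ by a matrix over the ring of integers of $\mathbb K$. For two such words, write
$$
w_z(u)-w_{\tilde z}(u)=Q(u)/Q_1(u),
$$
where $Q_1$ is the product of the two denominators. The polynomials $Q\ne0$ and $Q_1$ have degree at most two. Their coefficients are algebraic integers all of whose conjugates have modulus $e^{O(n)}$.

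Let $P$ be the product of the conjugates of $Q$. It is a nonzero integer polynomial of degree at most $2[\mathbb K:\mathbb Q]$. For some constant $H>1$, its height is at most $H^n$ and
$$
|w_z(x)-w_{\tilde z}(x)|\ge H^{-n}|P(x)| .
$$
By Lemma~\ref{lem:gelfond}, every transcendental $x\in X$ is separated. These points have full measure, contrary to Proposition~\ref{prop:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometric} for non-affine $h$]
Suppose that $h_*\mu\not\perp\nu$, and form the maps $g_k$ in \eqref{eq:conjugates}. They are algebraic and overlap $\mu$. Choose $k$ with $y_k\ne h(\infty)$. The two fixed points of $g_k$ are $h^{-1}(\infty)$ and $h^{-1}(y_k)$, and both are finite. So $g_k$ is not affine, which contradicts Proposition~\ref{prop:mobius}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
If $\mu\not\perp\nu$, Lemma~\ref{lem:recurrence} gives a branch of some $G^k$, with $k\ge1$, that overlaps $\mu$. In terms of the convergents of $y$, this branch is
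$$
u\longmapsto\frac{p_k-q_ku}{q_{k-1}u-p_{k-1}},\qquad q_{k-1}\ge1 .
$$
It has integer coefficients and is not affine. This contradicts Proposition~\ref{prop:mobius}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:common}]
Both maps have countably many M\"obius branches, so they send atomic, non-atomic singular and absolutely continuous measures to measures of the same type. The three parts of a common invariant probability are therefore invariant under both maps.

The non-atomic singular part vanishes by Theorem~\ref{thm:gauss}. The absolutely continuous part is a multiple of $\lambda$, by ergodicity of $\lambda$ under $T_b$. It vanishes because $G$ does not preserve $\lambda$. Finally, every atom of a finite invariant measure is a periodic point. The periodic points of $T_b$ are rational, and the only rational periodic point of $G$ is zero.
\end{proof}

\section{The rational affine maps and further questions}\label{sec:scope}

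\subsection{The excluded maps}

Theorem~\ref{thm:geometric} fails for rational affine maps in general. Let $\mu$ be non-atomic, singular and $T_2$-invariant. Then $\nu\coloneqq(T_3)_*\mu$ is $T_2$-invariant, and $h_*\mu\not\perp\nu$ for one of the branches $h(x)=3x-d$. For $a=3$, $b=2$ and $h$ the identity, the conclusion of the theorem would solve Furstenberg's problem.

Our proof does not reach that case. For a rational affine map the compositions can collapse to polynomially many maps, so \eqref{eq:separated} is unavailable. This is comparable to the resonant case of \cite{Zhao}, where the telescoping sum has mass zero.

In Corollary~\ref{cor:beta}, irrationality of $\beta$ alone is not enough. For $\beta=\sqrt2$, the maps $T_\beta^2$ and $T_2$ agree on $[0,1/\sqrt2)$. Let $\mu$ be a non-atomic $T_2$-invariant probability carried by the binary expansions without two consecutive ones. It is singular and is carried by $[0,2/3]$. The probability $\frac12(\mu+(T_\beta)_*\mu)$ is $T_\beta$-invariant and is not singular to $\mu$.

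\subsection{Further questions}

We leave two questions open.

First, does Theorem~\ref{thm:geometric} hold for non-affine M\"obius maps with transcendental coefficients, or for all non-affine real-analytic maps? Section~\ref{sec:compare} makes no arithmetic assumption on $h$. What is missing is the separation \eqref{eq:separated} at typical points of a measure of dimension zero.

Second, does almost every point of a non-atomic $T_b$-invariant measure have a dense Gauss orbit? This is a measure version of a problem in \cite{H26}. Theorem~\ref{thm:gauss} compares the measure with each Gauss-invariant probability, but it does not control individual Gauss orbits.

\section*{Use of generative AI}
This paper, including its proofs, was written by an AI model. It has not been refereed.

\begin{thebibliography}{99}

\bibitem{EFS} M. Einsiedler, L. Fishman and U. Shapira, \emph{Diophantine approximations on fractals}, Geom. Funct. Anal. \textbf{21} (2011), 14--35.

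\bibitem{Furstenberg} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory \textbf{1} (1967), 1--49.

\bibitem{Gelfond} A. O. Gel'fond, \emph{Transcendental and algebraic numbers}, Dover, New York, 1960.

\bibitem{H12} M. Hochman, \emph{Geometric rigidity of $\times m$ invariant measures}, J. Eur. Math. Soc. \textbf{14} (2012), 1539--1563; arXiv:1008.3548.

\bibitem{H14} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem{H18} M. Hochman, \emph{Smooth symmetries of $\times a$-invariant sets}, J. Mod. Dyn. \textbf{13} (2018), 187--197.

\bibitem{H26} M. Hochman, \emph{Dense $\times b$-orbits from $\times a$-invariant sets and measures, in zero entropy}, arXiv:2609.21481.

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Equidistribution from fractal measures}, Invent. Math. \textbf{202} (2015), 427--479.

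\bibitem{Host} B. Host, \emph{Nombres normaux, entropie, translations}, Israel J. Math. \textbf{91} (1995), 419--428.

\bibitem{Johnson} A. S. A. Johnson, \emph{Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers}, Israel J. Math. \textbf{77} (1992), 211--240.

\bibitem{Kakutani} S. Kakutani, \emph{On equivalence of infinite product measures}, Ann. of Math. \textbf{49} (1948), 214--224.

\bibitem{KS} A. Katok and R. J. Spatzier, \emph{Invariant measures for higher-rank hyperbolic abelian actions}, Ergodic Theory Dynam. Systems \textbf{16} (1996), 751--778.

\bibitem{Rudolph} D. J. Rudolph, \emph{$\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 395--406.

\bibitem{Tong} Y. Tong, \emph{Common invariant measures and minimality for circle maps}, arXiv:2612.26904.

\bibitem{Zhao} H. Zhao, \emph{Common invariant measures for beta-transformations: affine relations and squared bases}, arXiv:2609.31156.

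\end{thebibliography}
\end{document}
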